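# Prime iterates, quadratic growth of periodic orbits, and pseudo-rotations of $\mathbb{CP}^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Hamiltonian diffeomorphism of $\mathbb{CP}^n$ with nondegenerate periodic points has either exactly $n+1$ periodic points, or at least $cT^2/\log T$ periodic orbits of period at most $T$ for all large $T$. The best previous bound for $n\ge2$ was $cT/\log T$. This answers a question of Albach, Hryniewicz and Oancea for nondegenerate maps. We also prove the Ginzburg–Kerman conjecture that every pseudo-rotation of $\mathbb{CP}^n$ is balanced. We deduce that ghost pseudo-rotations do not exist, and that the Ginzburg–Gürel matching conjecture holds at every non-resonant fixed point.

## 1. Introduction

Kerman [Ke] studies periodic points through prime iterates, using two observations.

1. A fixed point of $\varphi^p$ is either a fixed point of $\varphi$, whose action and mean index are multiplied by $p$, or a point of minimal period $p$.
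2. By Vinogradov's theorem, the resulting linear motion on a torus keeps its recurrence when sampled only at primes.

We use this approach on two other problems. Theorem A rests on the first observation, and Theorems B–D use both.

Throughout, $(M^{2n},\omega)$ is closed, simply connected and monotone. We normalize so that $\omega(\pi_2(M))=\mathbb Z$ and $c_1=N_M[\omega]$ with $N_M\geq1$. Put $b=\dim H_*(M;\mathbb Q)$.

### 1.1. Growth of periodic orbits

Let $P(T)$ be the number of periodic orbits of $\varphi$ of minimal period at most $T$. Albach, Hryniewicz and Oancea [AHO, Problem 3] ask whether every Hamiltonian diffeomorphism of $\mathbb{CP}^n$ with infinitely many periodic orbits satisfies
$$\liminf_{T\to\infty}\frac{\log P(T)}{\log T}\ge2 .$$
Their Problem 1 asks the same on any closed symplectic manifold.

The answer is known to be yes on $S^2$ [Alb]. In higher dimensions, the best result we know is due to Shelukhin [Sh]. When $\operatorname{Fix}\varphi$ is finite, put
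$$N(\varphi;\mathbb F)=\sum_{x\in\operatorname{Fix}\varphi}\dim HF^{\rm loc}(\varphi,x;\mathbb F).$$
If the even rational quantum homology is semisimple and $N(\varphi;\mathbb Q)>b$, he finds one orbit of each large prime period. This gives $P(T)\ge cT/\log T$. His theorem is reproved or extended in [All, AL, BX], and the growth bound in [BSWX] has the same order.

We replace one orbit per prime by linearly many. Below, $\beta$ denotes boundary depth.

**Theorem A.** *Suppose that the even rational quantum homology of $M$ is semisimple, as for $\mathbb{CP}^n$ and complex Grassmannians. Let $\varphi$ be a Hamiltonian diffeomorphism with finitely many fixed points and $N(\varphi;\mathbb Q)>b$. Then $\beta(\varphi;\mathbb Q)>0$, and for every large prime $p$, either $\operatorname{Fix}\varphi^p$ is infinite or*
$$\sum_{z}\dim HF^{\rm loc}(\varphi^p,z;\mathbb F_p)\ \ge\ \frac{p\,\beta(\varphi;\mathbb Q)-1}{4n}-N(\varphi;\mathbb Q).$$
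*The sum contains **one** point $z$ from each orbit of minimal period $p$.*

**Corollary A′.** *Let $M$ be as in Theorem A, and suppose all iterates of $\varphi$ are nondegenerate. Then either $\varphi$ has exactly $b$ periodic points, or $P(T)\ge cT^2/\log T$ for some $c>0$ and all large $T$.*

Thus Problem 3 has a positive answer for nondegenerate maps, and so does Problem 1 for nondegenerate maps of these manifolds.

### 1.2. Pseudo-rotations

The other alternative on $\mathbb{CP}^n$ is a *pseudo-rotation*: a Hamiltonian diffeomorphism $\varphi=\varphi_H$ with exactly $n+1$ periodic points. We now allow these points to be degenerate.

We recall some known facts (see §5.1). Each capped fixed point has one-dimensional local Floer homology. We call its degree the *index* $\mu$; in the nondegenerate case it is the Conley–Zehnder index. For each $j\in\mathbb Z$, exactly one capped fixed point $\bar x_j$ has index $2j-n$. After adding a constant to $H$, action and mean index satisfy $\mathcal A=\Delta/(2n+2)$.

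Put $a_j=\mathcal A(\bar x_j)$ for $0\le j\le n$. Consider the true rotation generated by
$$Q([z])=\sum_j a_j|z_j|^2/|z|^2,$$
and let $\bar y_0,\dots,\bar y_n$ be the coordinate points with constant cappings.

Ginzburg and Gürel [GG4] discuss three open questions.

- **Is every pseudo-rotation balanced**, meaning $\sum_j a_j=0$? This conjecture goes back to Ginzburg and Kerman [GK].
- **Do the actions and linearized flows always match those of a true rotation?**
- **Do ghosts exist?** A ghost is a pseudo-rotation of $\mathbb{CP}^2$ with all iterates nondegenerate and with Floquet multipliers of the first kind $(\lambda,\lambda)$, $(\lambda,\eta)$, $(\eta,\eta)$, where $\lambda=\bar\eta^2$.

The case $n=1$ is known. For pseudo-rotations with all iterates nondegenerate, [GG4] treats $\mathbb{CP}^2$ apart from ghosts. In higher dimensions it matches the multipliers assuming also that $\varphi$ is balanced and that the multipliers of the rotation satisfy distinctness conditions.

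**Theorem B.** *Every pseudo-rotation of $\mathbb{CP}^n$ is balanced. Moreover, for all $0\le i\le n$ and $k\ge1$, the iterates $\bar x_i^k$ and $\bar y_i^k$ have the same action, mean index and index.*

Call $i$ *non-resonant* if $a_j+a_l-2a_i\notin\mathbb Z$ for all $j,l\ne i$.

**Theorem C.** *Let $\varphi$ be any pseudo-rotation of $\mathbb{CP}^n$.*

1. *For every irrational $\theta$, the Krein signatures of $e^{2\pi\sqrt{-1}\theta}$ at $x_i$ and $y_i$ agree.*
2. *If $i$ is non-resonant, the linearized flows along $\bar x_i$ and $\bar y_i$ are conjugate in $\widetilde{\rm Sp}(2n)$. In particular, $x_i$ is elliptic and all its iterates are nondegenerate. At least two indices $i$ are always non-resonant.*
3. *Ghost pseudo-rotations do not exist.*

The same argument gives an explicit resonance relation on other manifolds.

**Theorem D.** *Let $\varphi$ be a nondegenerate Hamiltonian diffeomorphism of $M$ with exactly $b$ fixed points. Suppose that only finitely many primes occur as minimal periods. Then*
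$$\sum_{x\in\operatorname{Fix}\varphi}(-1)^{\mu(\bar x)}\bigl(\mu(\bar x)-\Delta(\bar x)\bigr)=0 .$$

### 1.3. What remains open

For degenerate maps, Theorem A counts orbits with homological multiplicity. We do not settle Problem 3 for the unweighted count of degenerate orbits. At a resonant fixed point, Theorem C identifies only part of the linearization.

## 2. Conventions and quoted results

### 2.1. Floer homology and indices

We follow the conventions of [GG4]. The Hamiltonian $H^{(k)}(t,x)=kH(kt,x)$ generates $\varphi_H^k$. Recapping changes $\mathcal A$ by an integer $m$, and changes $\mu$ and $\Delta$ by $2N_Mm$. Both $\mathcal A$ and $\Delta$ are homogeneous under iteration.

The action spectrum $\operatorname{Spec}H$ is closed, has measure zero, and depends upper semicontinuously on $H$. The groups $HF_d^{<t}(H)$ are locally constant on the open set of pairs $(H,t)$ with $t\notin\operatorname{Spec}H$.

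The local Floer homology of an isolated capped orbit is supported in degrees $[\Delta-n,\Delta+n]$. If fixed points are isolated and an action window contains one critical value, the homology of the window is the direct sum of the local homologies at that value.

Let $x$ be a fixed point and $0<\theta<1/2$. Write $\kappa_x(\theta)$ for the Krein signature of $D\varphi(x)$ at $e^{2\pi\sqrt{-1}\theta}$, taken to be zero if this is not an eigenvalue. The sign is chosen so that a plane rotation of mean index $2\theta$ has $\kappa(\theta)=1$. Put
$$s(t)=\begin{cases}1-2(t-\lfloor t\rfloor),&t\notin\mathbb Z,\\0,&t\in\mathbb Z,\end{cases}
\qquad
\delta_x(k)=\sum_{0<\theta<1/2}\kappa_x(\theta)\,s(k\theta).$$

**(I1)** [SZ, Lo] If $x^k$ is nondegenerate, then $\mu(\bar x^k)=k\Delta(\bar x)+\delta_x(k)$.

**(I2)** [GG2, Theorem 1.1 and its proof] Suppose that $x$ is isolated in $\operatorname{Fix}\varphi^d$, that $d\mid k$, and that $D\varphi^d(x)$ and $D\varphi^k(x)$ have the same generalized $1$-eigenspace. Then $HF^{\rm loc}(\bar x^k)$ is $HF^{\rm loc}(\bar x^d)$ shifted up in degree by
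$$(k-d)\Delta(\bar x)+\delta_x(k)-\delta_x(d).$$

The shift is read off from the proof in [GG2], which works over any field. That proof deforms the germ, preserving its linearization and both local homologies, to the product of a nondegenerate germ and a totally degenerate germ. The first factor shifts according to (I1). The second shifts by the change in its mean index. See also [HHM].

### 2.2. Filtered complexes

Fix a field $\mathbb F$ and put $R=\mathbb F[[q]]$. A *filtered complex* is a finite-dimensional $\mathbb F((q))$-space $X$ with a basis, an action assigned to each basis vector, and a differential that does not increase action. Multiplication by $q$ lowers action by $1$. Floer complexes of nondegenerate Hamiltonians are examples.

Such a complex splits into one-dimensional summands with zero differential and two-dimensional acyclic summands [UZ]. The action differences in the latter are the *bar lengths*. The largest is the *boundary depth* $\beta$. For Floer complexes, $\beta$ extends continuously to all Hamiltonians and depends only on the time-one map.

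For $t$ outside the spectrum, $X^{<t}$ is a free $R$-module. Let $\tau_t(X)$ be the $\mathbb F$-dimension of the torsion submodule of $H(X^{<t})$. We use two elementary facts.

**(T1)** A bar of length $\ell$ contributes a summand $R/q^e$ to $H(X^{<t})$, with $e\in\{\lfloor\ell\rfloor,\lceil\ell\rceil\}$. Indeed, $e$ counts the integer translates of the bar that contain $t$.

**(T2)** If the differential has rank $\rho$, then $\tau_t(X)$ is the least $q$-adic order of a $\rho\times\rho$ minor of its matrix in an $R$-basis of $X^{<t}$. This follows from Smith normal form.

### 2.3. Results of Shelukhin

All of the following are from [Sh].

**(S1)** Suppose $\operatorname{Fix}\varphi$ is finite. Then $\varphi$ has a finite bar over $\mathbb Q$ if and only if $N(\varphi;\mathbb Q)>b$. For large $p$, the numbers $N(\varphi;\mathbb F_p)$, $\beta(\varphi;\mathbb F_p)$ and $\dim H_*(M;\mathbb F_p)$ equal their rational counterparts.

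**(S2)** Suppose the even rational quantum homology is semisimple. Then for all large $p$,
$$\beta(\psi;\mathbb F_p)\le4n\qquad\text{for every }\psi\in\operatorname{Ham}(M).$$
The bound in [Sh] is $8n$, in the normalization $[\omega]=2c_1$.

**(S3)** Let $p$ be an odd prime, let $K^{(p)}$ be nondegenerate, and put $C=CF(K^{(p)};\mathbb F_p)$. Let $\sigma:C\to C$ be rotation of loops by $1/p$, followed by the continuation map restoring the almost complex structure. The equivariant Floer differential on $(C\oplus C)[[u]]$ has the form
$$d^{(0)}+u\,d^{(1)}+u^2d^{(2)}+\cdots .$$
No $d^{(i)}$ increases action, and $(C\oplus C,d^{(0)})$ is the mapping cone of $1-\sigma$.

Over the ground field $\mathbb F_p((u))$, this differential defines a filtered complex $\widehat C$, the Tate complex. Its homology has dimension $2\dim H_*(M;\mathbb F_p)$. Its nonzero bar lengths are $p$ times those of $CF(K;\mathbb F_p)$, each occurring twice.

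Statement (S3) is the filtered equivariant product isomorphism, which builds on [Se, ShZ]. In [Sh] it is used to prove the Smith inequality for total bar length.

## 3. Quadratic growth

The new step is to estimate the mapping cone of $1-\sigma$ directly. Its torsion has bounded order, and its number of torsion summands is controlled by the number of *orbits*, not the number of periodic points. In the aspherical case, $\sigma$-invariants appear in the sharpened Smith inequality of [ShZ].

**Proposition 1.** *Let $p$ be an odd prime and $B$ a positive integer such that $\beta(\psi;\mathbb F_p)\le B$ for all $\psi\in\operatorname{Ham}(M)$. Suppose $\operatorname{Fix}\varphi^p$ is finite. Put*
$$W=\sum_z\dim HF^{\rm loc}(\varphi^p,z;\mathbb F_p),$$
*with one $z$ from each $\varphi$-orbit in $\operatorname{Fix}\varphi^p$. Then*
$$BW\ge p\,\beta(\varphi;\mathbb F_p)-1.$$

*Proof.* Write $\varphi=\varphi_H$, $b_p=\dim H_*(M;\mathbb F_p)$ and $R=\mathbb F_p[[q]]$. Fix $t\notin\operatorname{Spec}H^{(p)}$. Let $K$ be a small one-periodic perturbation of $H$ with $K^{(p)}$ nondegenerate. Take $C$, $\sigma$ and $\widehat C$ from (S3), and put $X=\operatorname{Cone}(1-\sigma)$.

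*Step 1: the cone has a lot of torsion.* Setting $u=0$ cannot increase the rank of the differential. Hence
$$2b_p=\dim H(\widehat C)\le\dim H(X)=2\dim\ker\bigl(1-\sigma_*|_{H(C)}\bigr)\le2b_p .$$
So $\sigma_*$ is the identity on $H(C)$, and the differentials of $X$ and $\widehat C$ have the same rank $\rho$.

Use the basis of capped orbits with action in $(t-1,t)$. The equivariant differential then has entries in $\mathbb F_p[[u,q]]$. Setting $u=0$ cannot lower the $q$-adic order of a $\rho\times\rho$ minor. By (T2), (T1) and (S3),
$$\tau_t(X)\ \ge\ \tau_t(\widehat C)\ \ge\ 2\lfloor p\,\beta(K;\mathbb F_p)\rfloor. \tag{1}$$

*Step 2: this torsion is killed by $q^{2B}$.* Let $V=H(C^{<t})$, with torsion submodule $V_{\rm tor}$, and let $f=1-\sigma_*$ on $V$. By (T1), $q^BV_{\rm tor}=0$. By Step 1, $f$ vanishes after inverting $q$, so $f(V)\subset V_{\rm tor}$.

The torsion of $\operatorname{coker}f$ is therefore $V_{\rm tor}/f(V)$, and the torsion of $\ker f$ lies in $V_{\rm tor}$. Both are killed by $q^B$. The claim follows from the exact sequence
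$$0\to\operatorname{coker}f\to H(X^{<t})\to\ker f\to0 .$$
If $H(X^{<t})$ has $r$ nonzero cyclic torsion summands, we obtain
$$\tau_t(X)\le2Br. \tag{2}$$

*Step 3: there are at most $W$ summands.* Since $qX^{<t}=X^{<t-1}$, universal coefficients give
$$\dim H\bigl(X^{(t-1,t)}\bigr)=2b_p+2r .$$
Cut $(t-1,t)$ into windows $I$, each containing exactly one point of $\operatorname{Spec}H^{(p)}$. The long exact sequences give
$$\dim H\bigl(X^{(t-1,t)}\bigr)\le\sum_I\dim H(X^I)=2\sum_I\dim\ker\bigl(1-\sigma_*|_{H(C^I)}\bigr).$$

Each point of $\operatorname{Fix}\varphi^p$ has exactly one capping with action in $(t-1,t)$. For $K$ close to $H$, it follows that
$$\bigoplus_I H(C^I)=\bigoplus_{z\in\operatorname{Fix}\varphi^p}HF^{\rm loc}(\varphi^p,z;\mathbb F_p).$$
Loop rotation takes the loop through $z$ to the loop through $\varphi(z)$. The continuation trajectories counted within a window have small energy, so they stay in the isolating neighborhoods that define local Floer homology. Thus $\sigma_*$ cyclically permutes the summands belonging to each $\varphi$-orbit.

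An invariant vector is determined by one component from each orbit. The kernels above therefore have total dimension at most $W$, and so $r\le W$.

Together with (1) and (2), this gives $BW\ge p\,\beta(K;\mathbb F_p)-1$. Let $K\to H$. ∎

**Proof of Theorem A.** By (S1), $\beta(\varphi;\mathbb Q)>0$. Take $p$ large enough that (S1) and (S2) apply, and that no $D\varphi(x)$ with $x\in\operatorname{Fix}\varphi$ has a primitive $p$-th root of unity as an eigenvalue.

By (I2), the fixed points of $\varphi$ contribute $N(\varphi;\mathbb F_p)=N(\varphi;\mathbb Q)$ to $W$. Since $p$ is prime, every other orbit in $\operatorname{Fix}\varphi^p$ has minimal period $p$. Apply Proposition 1 with $B=4n$. ∎

**Proof of Corollary A′.** Floer's theorem gives at least $b$ fixed points. If there are more than $b$ periodic points, some iterate $\psi=\varphi^k$ has more than $b$ fixed points.

All local homologies are one-dimensional. By Theorem A, $\psi$ has at least $c'p$ orbits of minimal period $p$ for every prime $p\ge p_0$, where $c'>0$. Each lies in a $\varphi$-orbit of period at most $kp$, and a $\varphi$-orbit contains at most $k$ orbits of $\psi$. The prime number theorem now gives, for large $T$,
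$$P(T)\ge\frac{c'}{k}\sum_{p_0\le p\le T/k}p\ \ge\ \frac{c\,T^2}{\log T}.\qquad∎$$

## 4. Two tools at prime iterates

From now on, coefficients are rational.

### 4.1. A congruence

For $t\notin\operatorname{Spec}H$, define
$$\nu_H(t)=\sum_d(-1)^{d+n}\Bigl(\dim HF_d^{<t}(H)-\dim HF_d^{<-1/2}(0)\Bigr).$$
The sum is finite. Indeed, $\mathcal A-\mu/(2N_M)$ is bounded on the generators of a Floer complex. So both groups vanish for $d\gg0$, and both equal the total Floer homology for $d\ll0$.

The function $\nu_H(t)$ is locally constant in $(H,t)$, and $\nu_0(t)=\chi(M)\lceil t\rceil$. For nondegenerate $H$, the long exact sequence gives
$$\nu_H(t')-\nu_H(t)=\sum_{t<\mathcal A(\bar x)<t'}\epsilon(x), \tag{3}$$
where $\epsilon(x)=(-1)^{\mu(\bar x)+n}=\operatorname{sign}\det(1-D\varphi(x))$. We will also use Hermite's identity
$$\sum_{m=0}^{p-1}\Bigl\lceil\frac{t-m}{p}-e\Bigr\rceil=\lceil t-pe\rceil. \tag{4}$$

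The next statement is an analogue of Dold's congruences. Related results for finite action windows are in [CG]. What matters here is that the congruence holds with no additive constant.

**Proposition 2.** *For every $H$, every odd prime $p$, and every $t\notin\operatorname{Spec}H^{(p)}$,*
$$G(H,t):=\nu_{H^{(p)}}(t)-\sum_{m=0}^{p-1}\nu_H\Bigl(\frac{t-m}{p}\Bigr)\equiv0\pmod p .$$

*Proof.* All terms are defined, because $p\operatorname{Spec}H+\mathbb Z\subset\operatorname{Spec}H^{(p)}$.

Suppose first that $H^{(p)}$ is nondegenerate. We compute the jumps of $G(H,\cdot)$ from (3).

A fixed point $x$ of $\varphi$ has the same sign for $\varphi$ and $\varphi^p$, since $p$ is odd. It makes the first term jump by $\epsilon(x)$ at each point of $p\mathcal A(\bar x)+\mathbb Z$. It makes the sum jump by $\epsilon(x)$ at the points
$$p(\mathcal A(\bar x)+l)+m,\qquad l\in\mathbb Z,\quad 0\le m<p.$$
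These are the same points, each occurring once, so the two contributions cancel.

The other fixed points of $\varphi^p$ come in orbits of exactly $p$ points, with equal signs and equal actions modulo $\mathbb Z$. Their jumps are divisible by $p$. Thus $G(H,t)\bmod p$ is independent of $t$.

The same holds for arbitrary $H$. Given two values of $t$, perturb $H$ so that $H^{(p)}$ is nondegenerate, and use local constancy.

The resulting element of $\mathbb Z/p$ is a locally constant function of $H$. It is therefore constant along the segment from $0$ to $H$. At $H=0$ it vanishes by (4). ∎

Let $d_1,\dots,d_b$ be the degrees of a homogeneous basis of $H_*(M)$. Call $H$ *split* if there are real numbers $e_i(H)$ such that
$$\nu_H(t)=\sum_i(-1)^{d_i}\lceil t-e_i(H)\rceil\qquad(t\notin\operatorname{Spec}H).$$
In that case put $E(H)=\sum_i(-1)^{d_i}e_i(H)$. This is well defined, since $\int_0^1\lceil t-e\rceil\,dt=1-e$.

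**Corollary 3.** *If $p>2b$ is prime and both $H$ and $H^{(p)}$ are split, then*
$$E(H^{(p)})-pE(H)\in p\mathbb Z.$$

*Proof.* By (4),
$$G(H,t)=\sum_i(-1)^{d_i}\Bigl(\lceil t-e_i(H^{(p)})\rceil-\lceil t-pe_i(H)\rceil\Bigr).$$
The right side is a step function whose jumps have size at most $2b<p$. Almost all its values lie in $p\mathbb Z$, so it equals a single element of $p\mathbb Z$ almost everywhere. Its integral over $[0,1]$ is $pE(H)-E(H^{(p)})$. ∎

### 4.2. Recurrence along primes

Corollary 3 will give identities for large prime iterates. Following Kerman, we use equidistribution along primes to draw conclusions about $\varphi$ itself. Write $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $\mathbf e(t)=e^{2\pi\sqrt{-1}t}$.

**Lemma 4.** *For any real $\theta_1,\dots,\theta_m$ and any $\varepsilon>0$, infinitely many primes $p$ satisfy $\|(p-1)\theta_j\|<\varepsilon$ for all $j$.*

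*Proof.* Choose an integer $L\ge1$ and a vector $\gamma=(\gamma_1,\dots,\gamma_r)$ such that $1,\gamma_1,\dots,\gamma_r$ are rationally independent and
$$\theta_j\in\tfrac1L\mathbb Z+\mathbb Z\gamma_1+\dots+\mathbb Z\gamma_r\qquad\text{for all }j.$$
It suffices to find infinitely many primes $p\equiv1\pmod L$ with $p\gamma$ close to $\gamma$ in $\mathbb R^r/\mathbb Z^r$.

Vinogradov's theorem [Vi] says that $\sum_{p\le Y}\mathbf e(p\alpha)=o(Y/\log Y)$ for irrational $\alpha$. For $0\ne h\in\mathbb Z^r$, it gives
$$\sum_{\substack{p\le Y\\ p\equiv1\ (L)}}\mathbf e(p\,h\cdot\gamma)
=\frac1L\sum_{a=0}^{L-1}\mathbf e(-a/L)\sum_{p\le Y}\mathbf e\bigl(p(h\cdot\gamma+a/L)\bigr)=o(Y/\log Y).$$
The primes congruent to $1$ modulo $L$ have positive relative density. By Weyl's criterion, $p\gamma$ is equidistributed along them. ∎

## 5. Proofs of Theorems B and D

### 5.1. Known facts about pseudo-rotations

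On $\mathbb{CP}^n$, Floer homology is one-dimensional in each degree $2j-n$ and zero in the other degrees. Let $c_j(H)$ be the corresponding spectral invariants, so that $c_{j+n+1}=c_j+1$. The invariants $c_0$ and $c_n$ belong to the point class and the fundamental class.

Poincaré duality gives $c_n(\bar K)=-c_0(K)$, where $\bar K$ generates the inverse flow [EP]. Together with the triangle inequality, this yields
$$c_0(H^{(k)})\le c_j(H^{(k+1)})-c_j(H)\le c_n(H^{(k)}). \tag{5}$$

Let $\varphi_H$ be a pseudo-rotation. Every iterate is also a pseudo-rotation. The following hold for all $k\ge1$.

**(P1)** We have $N(\varphi^k;\mathbb Q)=n+1$, by the main theorem of [Sh] or by Theorem A. By (S1) there are no finite bars, so the maps $HF^{<t}(H^{(k)})\to HF(H^{(k)})$ are injective.

**(P2)** [GG1; GG4, §3] The sequence $c_j(H^{(k)})$ is strictly increasing and lists the actions of all capped one-periodic orbits of $H^{(k)}$, each orbit occurring once. The orbit with action $c_j(H^{(k)})$ has nonzero local homology in degree $2j-n$. By (P1), its total local homology is one-dimensional.

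**(P3)** [GG1; GG4, §1.2] After adding a constant to $H$, all capped orbits of all iterates satisfy $\mathcal A=\Delta/(2n+2)$.

We use this normalization. Then $a_j=c_j(H)$, and $\operatorname{Spec}H^{(k)}$ is the disjoint union of the $n+1$ cosets $ka_j+\mathbb Z$. In particular, $a_i-a_j$ is irrational for $i\ne j$. Since $|\Delta-\mu|\le n$, we also have
$$\frac{j-n}{n+1}\le c_j(H^{(k)})\le\frac{j}{n+1}. \tag{6}$$

### 5.2. Proof of Theorem B

By (P1),
$$\nu_{H^{(k)}}(t)=\sum_{j=0}^n\lceil t-c_j(H^{(k)})\rceil .$$
Thus $H^{(k)}$ is split, and
$$E_k:=E(H^{(k)})=\sum_{j=0}^nc_j(H^{(k)}).$$
By (6), $|E_k|\le n/2$.

*Step 1: large prime iterates are balanced.* For a prime $p>2n+2$, Corollary 3 gives $E_p-pE_1\in p\mathbb Z$. Hence $\|E_1\|\le n/(2p)$. Letting $p\to\infty$ shows that $E_1\in\mathbb Z$. Then $E_p\in p\mathbb Z$, and the bound $|E_p|\le n/2$ forces $E_p=0$.

*Step 2: $\varphi$ is balanced.* Let $0<\varepsilon<1/(n+1)$. By Lemma 4, choose a prime $p>2n+2$ with $\|(p-1)a_j\|<\varepsilon$ for all $j$. Every point of $\operatorname{Spec}H^{(p-1)}$ is then within $\varepsilon$ of an integer. As in [GG3], (6) forces
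$$-\varepsilon<c_0(H^{(p-1)})\le0\le c_n(H^{(p-1)})<\varepsilon .$$
By (5),
$$|E_1|=|E_p-E_1|\le(n+1)\varepsilon .$$
Since $\varepsilon$ is arbitrary, $\sum a_j=E_1=0$. Applying this to each iterate gives $E_k=0$ for all $k$.

*Step 3: the indices.* Fix $i$ and $k$, and let $j$ satisfy $c_j(H^{(k)})=ka_i$. The points of $\operatorname{Spec}H^{(k)}$ in $(ka_i-1,ka_i]$ are
$$c_{j-n}(H^{(k)}),\ \dots,\ c_j(H^{(k)}).$$
Shifting a block of $n+1$ consecutive spectral invariants by one place increases its sum by $1$. So these points have sum $E_k+j-n=j-n$.

The same points are $ka_l+\lfloor k(a_i-a_l)\rfloor$ for $0\le l\le n$. Since $\sum a_l=0$, comparing the two sums gives
$$\mu(\bar x_i^k)=2j-n=\sum_{l\ne i}\bigl(2\lfloor k(a_i-a_l)\rfloor+1\bigr). \tag{7}$$
Also,
$$\Delta(\bar x_i)=(2n+2)a_i=\sum_{l\ne i}2(a_i-a_l). \tag{8}$$

The orbit $\bar y_i$ has action $a_i$. Its linearized flow is a direct sum of plane rotations with mean indices $2(a_i-a_l)$, $l\ne i$. Hence (7) and (8) are exactly $\mu(\bar y_i^k)$ and $\Delta(\bar y_i)$. ∎

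### 5.3. Proof of Theorem D

Write $\varphi=\varphi_H$, and let $k$ be $1$ or a large prime. Then $\varphi^k$ is nondegenerate and has the same $b$ fixed points as $\varphi$, with the same signs $\epsilon(x)$. Its Floer differential therefore vanishes.

We can order and cap these fixed points so that their indices for $H^{(k)}$ are $d_i-n$. Thus $H^{(k)}$ is split, and the numbers $e_i(H^{(k)})$ are their actions.

The quantity $\alpha(x)=\mathcal A(\bar x)-\Delta(\bar x)/(2N_M)$ is independent of the capping and homogeneous under iteration. Put
$$D_k=\sum_x\epsilon(x)\delta_x(k),\qquad\text{so that}\quad |D_k|\le nb.$$
Poincaré duality gives $\sum_i(-1)^{d_i}(d_i-n)=0$. By (I1), it follows that
$$E(H^{(k)})=k\sum_x\epsilon(x)\alpha(x)-\frac{D_k}{2N_M}.$$

Corollary 3 now gives $D_p-pD_1\in2N_Mp\,\mathbb Z$ for all large primes $p$. Dividing by $p$ and letting $p\to\infty$ shows that $D_1\in2N_M\mathbb Z$. Hence $D_p\in2N_Mp\,\mathbb Z$, and so $D_p=0$ for all large $p$.

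Apply Lemma 4 to the finitely many angles $\theta\in(0,1/2)$ that occur in $D_k$. Since $s$ is continuous at these angles, $D_p\to D_1$ along a sequence of primes. Therefore $D_1=0$, which is the assertion by (I1). ∎

## 6. Proof of Theorem C

We need to recover Krein signatures from an index sequence. The next lemma is a variant, allowing periodic errors, of a consequence of the index divisibility theorem of [GG4].

**Lemma 5.** *Let $F\subset(0,1/2)$ be a finite set of irrational numbers. If the sequence*
$$k\mapsto\sum_{\theta\in F}w_\theta\,s(k\theta)$$
*is periodic, then every $w_\theta$ is zero.*

*Proof.* The function $s$ has mean zero, and its $m$-th Fourier coefficient is $1/(\pi\sqrt{-1}\,m)$ for $m\ne0$. For irrational $\theta$ and real $\eta$, we claim that
$$\lim_{Y\to\infty}\frac1Y\sum_{k=1}^Ys(k\theta)\,\mathbf e(-k\eta)=
\begin{cases}\dfrac1{\pi\sqrt{-1}\,m},&\eta\equiv m\theta \pmod 1,\ m\ne0,\\[2mm]0,&\text{otherwise.}\end{cases} \tag{9}$$
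The corresponding formula is immediate for a trigonometric polynomial $g$. By equidistribution, the mean of $|s-g|(k\theta)$ is $\|s-g\|_{L^1}$. Approximating $s$ in $L^1$ proves (9).

Discard the elements of $F$ with $w_\theta=0$, and suppose some remain. There is a $\theta_0\in F$ that is not congruent modulo $1$ to any $m\theta$ with $\theta\in F$ and $|m|\ge2$. Otherwise, following such relations around a cycle would make an element of $F$ rational.

Since $F\subset(0,1/2)$, the only remaining relation $\theta_0\equiv m\theta$ has $\theta=\theta_0$ and $m=1$. By (9), the mean of our sequence against $\mathbf e(-k\theta_0)$ is $w_{\theta_0}/(\pi\sqrt{-1})\ne0$. For a periodic sequence this mean is zero, because $\theta_0$ is irrational. This is a contradiction. ∎

**Proof of (1).** Let $L$ be a common multiple of the orders of all roots of unity among the eigenvalues of $D\varphi(x_i)$. Put
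$$r(k)=\mu(\bar x_i^k)-k\Delta(\bar x_i)-\delta_{x_i}(k).$$
For $d=\gcd(k,L)$, the matrices $D\varphi^d(x_i)$ and $D\varphi^k(x_i)$ have the same generalized $1$-eigenspace. By (I2), $r(k)=r(d)$. Thus $r$ is periodic.

Theorem B and (I1) give
$$\delta_{y_i}(k)-\delta_{x_i}(k)=r(k).$$
The terms on the left with rational $\theta$ are periodic. Lemma 5, applied to the remaining terms, shows that $\kappa_{x_i}(\theta)=\kappa_{y_i}(\theta)$ for every irrational $\theta$.

**Proof of (2).** With congruences taken modulo $1$,
$$\kappa_{y_i}(\theta)=\#\{l:a_i-a_l\equiv\theta\}-\#\{l:a_i-a_l\equiv-\theta\}. \tag{10}$$
The $n$ numbers $a_i-a_l$, $l\ne i$, are irrational and distinct modulo $1$. If $i$ is non-resonant, no two of them are opposite modulo $1$. By (1),
$$\sum_{\theta\in(0,1/2)\setminus\mathbb Q}|\kappa_{x_i}(\theta)|=n.$$

The absolute value of a Krein signature is at most the multiplicity of the eigenvalue. So these eigenvalues and their conjugates exhaust the spectrum of $D\varphi(x_i)$, and each is simple. Hence $D\varphi(x_i)$ is symplectically conjugate to the sum of plane rotations determined by the signatures. That sum is the linearization at $y_i$.

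Distinct lifts of a symplectic matrix to $\widetilde{\rm Sp}(2n)$ have distinct mean indices. By (8), the linearized flows are therefore conjugate as well.

Finally, the $a_j$ are distinct in the $\mathbb Q$-vector space $\mathbb R/\mathbb Q$. Choose a $\mathbb Q$-linear functional taking distinct values on them. The indices at which it is largest and smallest are non-resonant.

**Proof of (3).** By (10), $|\kappa_{y_i}(\theta)|\le1$ for all $\theta$. A ghost has a fixed point with multipliers of the first kind $(\lambda,\lambda)$, where $\lambda$ is not a root of unity. At that point $|\kappa(\theta)|=2$ for an irrational $\theta$. This contradicts (1). ∎

## References

- **[Alb]** B. Albach, *Quadratic growth of geodesics on the two-sphere*, preprint.
- **[AHO]** B. Albach, U. Hryniewicz, A. Oancea, contribution to *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.
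- **[All]** S. Allais, *On the Hofer–Zehnder conjecture on $\mathbb{CP}^d$ via generating functions*, with an appendix by E. Shelukhin, arXiv:2010.14172.
- **[AL]** M. Atallah, H. Lou, *On the Hofer–Zehnder conjecture for semipositive symplectic manifolds*, J. Mod. Dyn. 21 (2025).
- **[BSWX]** S. Bai, E. Shelukhin, N. Wilkins, G. Xu, *Quantum Steenrod powers and Hamiltonian maps*, arXiv:2607.25960.
- **[BX]** S. Bai, G. Xu, *Franks' dichotomy for toric manifolds, Hofer–Zehnder conjecture, and gauged linear sigma model*, arXiv:2309.07991.
- **[CG]** E. Çineli, V. Ginzburg, *On the iterated Hamiltonian Floer homology*, arXiv:1902.06369.
- **[EP]** M. Entov, L. Polterovich, *Calabi quasimorphism and quantum homology*, Int. Math. Res. Not. (2003).
- **[GG1]** V. Ginzburg, B. Gürel, *Action and index spectra and periodic orbits in Hamiltonian dynamics*, Geom. Topol. 13 (2009).
- **[GG2]** V. Ginzburg, B. Gürel, *Local Floer homology and the action gap*, J. Symplectic Geom. 8 (2010).
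- **[GG3]** V. Ginzburg, B. Gürel, *Hamiltonian pseudo-rotations of projective spaces*, Invent. Math. 214 (2018).
- **[GG4]** V. Ginzburg, B. Gürel, *Pseudo-rotations vs. rotations*, arXiv:1812.05782.
- **[GK]** V. Ginzburg, E. Kerman, *Homological resonances for Hamiltonian diffeomorphisms and Reeb flows*, arXiv:0901.4644.
- **[HHM]** D. Hein, U. Hryniewicz, L. Macarini, *Transversality for local Morse homology with symmetries and applications*, arXiv:1702.04609.
- **[Ke]** E. Kerman, *On primes and period growth for Hamiltonian diffeomorphisms*, arXiv:1205.3129.
- **[Lo]** Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.
- **[SZ]** D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).
- **[Se]** P. Seidel, *The equivariant pair-of-pants product in fixed point Floer cohomology*, Geom. Funct. Anal. 25 (2015).
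- **[Sh]** E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022); arXiv:1905.04769.
- **[ShZ]** E. Shelukhin, J. Zhao, *The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology*, J. Symplectic Geom. 19 (2021).
- **[UZ]** M. Usher, J. Zhang, *Persistent homology and Floer–Novikov theory*, Geom. Topol. 20 (2016).
- **[Vi]** I. M. Vinogradov, *The Method of Trigonometrical Sums in the Theory of Numbers*, Interscience, 1954.
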